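\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\hyp}{{\mathbb H}^2}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\preu}{\noindent{\sl Proof:~}}
\newcommand{\bull}{~\textsc{q.e.d.}\medskip}

\begin{document}
\title{Affine Actions of Surface Groups:\\ Fuchsian Extensions and the Least Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $\G$ is the fundamental group of a closed orientable surface $S$ of genus at least 2, and {\it proper} means properly discontinuous. A discrete faithful representation $\iota:\G\to SL(2,\rr)$ turns every $SL(2,\rr)$-module into a $\G$-module. We write $V_m$ for the irreducible one of dimension $m$.

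F.~Labourie \cite{Lab} proved that an affine action of $\G$ with linear part $V_m$ is never proper. For $m=3$ this is due to G.~Mess \cite{Mess} (see also \cite{GM}), and in that dimension no hypothesis on the linear part is needed. J.~Danciger and T.~Zhang \cite{DZ} (see also \cite{Lab2}) extended Labourie's theorem to Hitchin linear parts. On the other hand, J.~Danciger, F.~Gu\'eritaud and F.~Kassel \cite{DGK} found proper actions of $\G$ on $\rr^6$, and M.~Bridgeman, R.~Canary and A.~Sambarino \cite{BCS} recently found many more in the same dimension.

We determine the dimensions in which the hypothesis on the linear part can be dropped.

\begin{theorem}\label{main}
The group $\G$ has a proper affine action on $\rr^N$ if and only if $N\geq 5$.
\end{theorem}

Both directions rest on the following extension of Labourie's theorem. An affine action is {\it of type $(m,r)$} if its linear part has a submodule $V_m$ with quotient $V_r$.

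\begin{theorem}\label{fuchs}
Fix any discrete faithful representation $\iota$.
\begin{itemize}
\item[(i)] Let $\tau$ be a finite dimensional representation of $SL(2,\rr)$, irreducible or not. No affine action with linear part $\tau\circ\iota$ is proper.
\item[(ii)] Let $m,r$ be positive integers, not both odd. There is a proper action of type $(m,r)$ if and only if $m\equiv 3 \pmod 4$ and $m<2r$.
\end{itemize}
\end{theorem}

Part (i) answers Question 1 of S.~Ghosh \cite{Gho}, who treated certain cocycles in the module $\mathfrak{sl}(n,\rr)$. The type $(3,2)$ gives the actions on $\rr^5$.

In higher dimensions, these examples show how far the theorem of Danciger and Zhang can go. Its essential case concerns Hitchin linear parts in $SO(n+1,n)$.

\begin{theorem}\label{ortho}
Let $n\geq1$. The group $\G$ has a proper affine action on $\rr^{2n+1}$ with linear part Zariski dense in $SO(n+1,n)$ if and only if $n$ is odd and $n\geq 3$.
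\end{theorem}

What is new here is existence. Even $n$ were excluded by H.~Abels, G.~Margulis and G.~Soifer \cite{AMS}, who also constructed actions of free groups for odd $n$.

\begin{coro}\label{comp}
For $N\geq 7$, a connected component of $\Hom(\G,SL(N,\rr))$ contains the linear part of a proper affine action if and only if it is not a Hitchin component.
\end{coro}

The problem of finding these components is raised in \cite{DGK}. We leave undecided one component for $N=5$ and, in odd genus, one for $N=6$. We also do not classify the types $(m,r)$ with $m$ and $r$ both odd.

As in \cite{Lab} and \cite{GLM}, we express the Margulis invariant \cite{Mar} as the integral of a function along the geodesic flow. The obstructions come, as in \cite{Lab}, from the vanishing of the mean of this function. For a non split extension the function acquires a quadratic part, and the examples come from making it positive. Our formula has the same shape as M.~Wolf's formula for the Weil--Petersson Hessian of length \cite{Wolf}.

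\section{Affine actions, connections and the geodesic flow}

In this section we turn properness into a property of a differential equation.

\subsection{Notation}

Let $G=SL(2,\rr)$, and identify $\G$ with $\iota(\G)$. Let $\hyp$ be the upper half plane, with coordinate $z=x+iy$ and area form $\vol$. Put
$$X=\mathrm{diag}(1/2,-1/2),\qquad a_t=\exp(tX),\qquad M=\G\backslash G.$$
The flow $\varphi_t(g)=ga_t$ on $M$ is a double cover of the geodesic flow. It is Anosov, and mixing for the Haar probability measure $\lambda$. A dot denotes the derivative along the flow.

We view $V_{k+1}$ as the space of homogeneous polynomials of degree $k$ in the basis $e_1,e_2$ of $\rr^2$. For a vector $F$ in a $G$-module $V$, let $F_j$ be its component in the eigenspace of $X$ with eigenvalue $j$. The kernel of $X$ is zero in $V_{2n}$. In $V_{2n+1}$ it is spanned by $e_1^ne_2^n$, and there we identify $F_0$ with a number.

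For a continuous function $F$ on $M$ and $j>0$, put
$$R_jF=\int_0^\infty e^{-jt}F\circ\varphi_{-t}\,dt,\qquad R_{-j}F=-\int_0^\infty e^{-jt}F\circ\varphi_{t}\,dt.$$
For $F:M\to V$, put $RF=\sum_{j\neq0}R_jF_j$. Then $\sigma=RF$ is the only bounded solution of
$$\dot\sigma+X\sigma=F-F_0,\qquad \sigma_0=0.$$
If $F$ is H\"older, so is $RF$, possibly with a smaller exponent.

\subsection{Properness}

Suppose $\G$ acts on an affine space $\mathbb A$. The flat bundle $\mathcal A=\G\backslash(G\times\mathbb A)$ over $M$ carries the flow $\Phi_t[g,p]=[ga_t,p]$. The following observation comes from \cite{GLM}.

\begin{lemma}\label{flow}
The action fails to be proper if and only if $\Phi$ has arbitrarily long orbit segments with both ends in a fixed compact set.
\end{lemma}

\preu Suppose $\g_np_n=q_n$, with distinct $\g_n$ and bounded $p_n,q_n$. Write $\g_n^{-1}=k_na_{t_n}l_n^{-1}$ with $k_n,l_n\in SO(2)$ and $t_n\geq0$. Then $t_n\to\infty$ and $\Phi_{t_n}[k_n,p_n]=[l_n,q_n]$.

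Conversely, suppose this last relation holds with $t_n\to\infty$ and with $k_n,l_n\in G$ and $p_n,q_n$ bounded. There are $\g_n$ with $\g_nk_na_{t_n}=l_n$ and $\g_np_n=q_n$, and they tend to infinity.\bull

We say that the action {\it has drift} if there are $T>0$ and a continuous function $\Psi$ on $\mathcal A$, affine on each fibre, such that the linear part of $\Psi$ is flow invariant and
$$\Psi\circ\Phi_T-\Psi>0.$$
In that case $\Psi\circ\Phi_t-\Psi$ is a function on $M$, which tends uniformly to infinity with $t$. Hence {\it an action with drift is proper}.

\subsection{Flat connections}

For a $G$-module $V$, let $\Omega^1(V)$ be the space of smooth $\G$-equivariant 1-forms on $\hyp$ with values in $V$. A form $\Theta\in\Omega^1(V)$ defines a function $\hat\Theta:M\to V$ by
$$\hat\Theta(g)=g^{-1}\,\Theta\Big(\frac{d}{dt}\Big|_{t=0}ga_t\cdot i\Big).$$

Consider an affine action with linear part $V$, and choose a smooth equivariant map $o:\hyp\to\mathbb A$. A point $p$ corresponds to the function $s=p-o$. These functions are the solutions of $ds=B$, where $B=-do\in\Omega^1(V)$ is closed.

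For an action of type $(m,r)$, choose moreover a smooth equivariant family of complements to $V_m$, indexed by $\hyp$. Then $p-o$ becomes a pair $(w,s)$ with values in $V_m\oplus V_r$, and the points of $\mathbb A$ are the solutions of a system
\begin{equation}\label{system}
ds=B,\qquad dw=As+C.
\end{equation}
Here $A\in\Omega^1(\Hom(V_r,V_m))$, $B\in\Omega^1(V_r)$ and $C\in\Omega^1(V_m)$ satisfy the integrability conditions
\begin{equation}\label{flat}
dA=0,\qquad dB=0,\qquad dC=A\wedge B.
\end{equation}
Changing our two choices adds arbitrary exact forms to $B$ and $A$, and modifies $C$. Conversely, given forms satisfying (\ref{flat}), the action of $\G$ on the affine space of solutions of (\ref{system}) is of type $(m,r)$.

Evaluating a solution at $g\cdot i$ and applying $g^{-1}$ identifies $\mathcal A$ with $M\times(V_m\oplus V_r)$. In these coordinates the orbits of $\Phi$ are the solutions of
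\begin{equation}\label{ode}
\dot s+Xs=\hat B,\qquad \dot w+Xw=\hat As+\hat C.
\end{equation}
When the linear part is a $G$-module $V$, only the first equation is present.

\section{Cohomology and automorphic forms}

We give here two tools for showing that a mean value vanishes.

\begin{lemma}\label{mean}
Let $\Theta\in\Omega^1(V)$ and write $d\Theta=q\,\vol$. If $\int_Mg^{-1}q(g\cdot i)\,d\lambda=0$, in particular if $\Theta$ is closed, then $\int_M\hat\Theta_0\,d\lambda=0$.
\end{lemma}

\preu Pull $\Theta$ back to $G$. For a left invariant vector field $Y$, the function $\theta_Y=g^{-1}\Theta(Y)$ is defined on $M$. Denoting by $L_Y$ the derivative along $Y$, we have
$$g^{-1}d\Theta(Y,Z)=L_Y\theta_Z-L_Z\theta_Y+Y\theta_Z-Z\theta_Y-\theta_{[Y,Z]}.$$
The left hand side is a constant multiple of $g^{-1}q(g\cdot i)$, and derivatives have mean zero. So $Y\mapsto\int\theta_Y\,d\lambda$ is a cocycle of the Lie algebra $\mathfrak{sl}(2,\rr)$. By Whitehead's lemma it equals $Y\mapsto Yv$ for some $v\in V$. Finally $\hat\Theta=\theta_X$ and $(Xv)_0=0$.\bull

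Put $v(z)=ze_1+e_2$. If $f$ is a holomorphic automorphic form of weight $k+2$ for $\G$, then
$$\omega_f=f(z)\,v(z)^k\,dz$$
is a closed equivariant form with values in $V_{k+1}\otimes\cc$. The Eichler--Shimura theorem \cite[Chapter 8]{Shi} states that every closed form in $\Omega^1(V_{k+1})$ is cohomologous to some $\re\omega_f$.

\begin{lemma}\label{orth}
For an action of type $(m,r)$ with $m\geq2r$, the forms $A,B,C$ can be chosen so that
$$\int_M\hat A\,(R\hat B)\,d\lambda=0,\qquad\int_M\hat C_0\,d\lambda=0.$$
\end{lemma}

\preu Let $\mathcal H_e\subset L^2(M)$ be the eigenspace of the Casimir operator for the eigenvalue $(e^2-1)/4$. These spaces are closed, flow invariant and mutually orthogonal for $e\geq1$. The usual lift to $M$ of a holomorphic form $f$ of weight $e+1$ lies in $\mathcal H_e$, and so does its conjugate. For $Y$ left invariant, $g^{-1}\omega_f(Y)$ is the product of this lift by a constant vector.

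The irreducible summands $V_e$ of $\Hom(V_r,V_m)$ satisfy $e\geq m-r+1>r$. By the Eichler--Shimura theorem, we may thus assume that the coordinates of $g^{-1}B(Y)$ lie in $\mathcal H_r$, and those of $g^{-1}A(Y)$ in $\bigoplus_{e>r}\mathcal H_e$. The first formula follows, because $R_j$ preserves $\mathcal H_r$. The second follows from Lemma \ref{mean}, because $dC=A\wedge B$.\bull

\section{The Margulis invariant as a function}

\subsection{Functions of mean zero}

A {\it period} of a function on $M$ is its integral over a closed orbit, possibly run through several times. The next lemma is a vector valued version of the lemma on Anosov flows in \cite{Lab}. Related criteria appear in \cite{GLM} and \cite{Gho}.

\begin{lemma}\label{periods}
Let $F:M\to\rr^l$ be H\"older, with $\int F\,d\lambda=0$, and let $\Lambda$ be the convex cone generated by its periods.
\begin{itemize}
\item[(a)] $\Lambda$ is a linear subspace, and every nonempty open cone in $\Lambda$ contains a period.
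\item[(b)] There are arbitrarily long closed orbits with uniformly bounded periods.
\end{itemize}
\end{lemma}

\preu We use Bowen's specification property \cite{Bow}, through its standard consequence for H\"older functions: there is a constant $K$ such that any two orbit segments can be {\it glued} into a closed orbit, whose length exceeds the sum of their lengths by at least 1, and whose period is within $K$ of the sum of the two integrals of $F$.

Let $\ell$ be a linear form which is nonnegative on $\Lambda$. By gluing, the integral of $\ell\circ F$ over any segment is at least $-K'$, for some constant $K'$. Suppose $\ell$ is positive on some period. Then there are $T$ and a nonempty open set $U$ such that the integral exceeds $K'+1$ on every segment of length $T$ starting in $U$. By ergodicity there is $c>0$ such that, for large $t$, a typical orbit contains at least $ct$ disjoint such segments before time $t$. Adding the gaps between them, the total integral is at least $ct-K'$. This contradicts the ergodic theorem. Thus $\ell$ vanishes on $\Lambda$, and so $\Lambda$ is a subspace.

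If $x=\sum x_ip_i$, where $x_i\geq0$ and the $p_i$ are periods, gluing the orbits with periods $\lfloor tx_i\rfloor p_i$ gives a period $tx+O(1)$. This proves (a).

For (b), we may assume $\Lambda\neq0$. Choose finitely many periods $p_i$ generating $\Lambda$ as a cone. After replacing them by multiples, every $x\in\Lambda$ satisfies $\langle x,p_i\rangle\leq-(K+1)|x|$ for some $i$. Then $|x+p_i|\leq|x|-K$ as soon as $|x|$ exceeds some constant $K''$. Start from the orbit of $p_1$, and repeatedly glue to the current orbit, of period $x$, the orbit of such a $p_i$. The lengths tend to infinity, and the periods stay in the ball of radius $K''+K+\max|p_i|$.\bull

\subsection{The Margulis function of an extension}

Consider an action of type $(m,r)$ with $m=2n+1$ and $r$ even. Put
$$\sigma=R\hat B,\qquad\mu=(\hat A\sigma+\hat C)_0.$$
Up to normalization, the periods of $\mu$ are the Margulis invariants of the action.

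\begin{proposition}\label{crit}
If $\int\mu\,d\lambda=0$, the action is not proper. If $\int\mu\,d\eta>0$ for every flow invariant probability measure $\eta$, the action has drift.
\end{proposition}

\preu If $\dot y=\mu$ along an orbit, then
$$s=\sigma,\qquad w=R(\hat A\sigma+\hat C)+y\,e_1^ne_2^n$$
solves (\ref{ode}). The first assertion now follows from Lemmas \ref{periods} and \ref{flow}.

For the second, the operator $R$ of the module $V_r^*$ provides a continuous map $\ell:M\to V_r^*$ with $\dot\ell(\xi)-\ell(X\xi)=-(\hat A\xi)_0$ for all $\xi\in V_r$. Put
$$\Psi=w_0+\ell(s-\sigma).$$
Along a solution of (\ref{ode}), $\xi=s-\sigma$ satisfies $\dot\xi=-X\xi$. Hence
$$\dot\Psi=\mu+(\hat A\xi)_0+\dot\ell(\xi)-\ell(X\xi)=\mu.$$
In particular the linear part of $\Psi$ is invariant. Lastly $\int_0^T\mu\circ\varphi_t\,dt$ is everywhere positive for some $T$. Otherwise, a limit of averages over long segments would be an invariant measure with $\int\mu\,d\eta\leq0$.\bull

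\section{Fuchsian actions and their extensions}

This section contains the proof of Theorem \ref{fuchs}.

\subsection{The obstructions}

Suppose first that the linear part is a $G$-module $V$. The function $\hat B_0:M\to\ker X$ has mean zero by Lemma \ref{mean}. If $y$ takes values in $\ker X$ and $\dot y=\hat B_0$, then $s=R\hat B+y$ is an orbit of $\Phi$. Lemmas \ref{periods} and \ref{flow} give part (i).

Next, consider an action of type $(m,r)$. Four cases must be excluded.

\medskip\noindent{\it Both $m$ and $r$ are even.} A nontrivial element of $\G$ has no eigenvalue 1, so it fixes a point.

\medskip\noindent{\it $m$ is even and $r$ is odd.} Let $\epsilon$ be our basis vector of $\ker X\subset V_r$, and put
$$\sigma=R\hat B,\qquad\zeta=R(\hat A\epsilon),\qquad\zeta'=R(\hat A\sigma+\hat C-\hat B_0\,\zeta).$$
If $\dot y=\hat B_0$, then $s=\sigma+y\epsilon$, $w=y\zeta+\zeta'$ solves (\ref{ode}). We conclude as in part (i).

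\medskip\noindent{\it $m\equiv1\pmod4$ and $r$ is even.} Let $J\in SO(2)$ be given by $Je_1=e_2$, $Je_2=-e_1$. Since $JX=-XJ$, every form satisfies $\hat\Theta(gJ)=-J^{-1}\hat\Theta(g)$. By uniqueness of bounded solutions, $\sigma(gJ)=J^{-1}\sigma(g)$. As $m=2n+1$ with $n$ even, $J$ fixes $e_1^ne_2^n$. Therefore $\mu(gJ)=-\mu(g)$, so $\mu$ has mean zero and Proposition \ref{crit} applies.

\medskip\noindent{\it $m$ is odd, $r$ is even and $m>2r$.} Here $\mu$ has mean zero by Lemma \ref{orth}, and Proposition \ref{crit} applies again.

\subsection{The construction}

The remaining types are $m=2n+1$, $r=k+1$, where $n$ and $k$ are odd and $n\leq k$. Define a bilinear map $\Pi:V_r\times V_r\to V_m$ by
$$\Pi(p^k,q^k)=\Big(\frac{\det(p,q)}{2i}\Big)^{k-n}p^nq^n,\qquad p,q\in\cc^2.$$
It is $G$-equivariant, and it is real and symmetric because $k-n$ is even. For the type $(3,2)$ it is just the product of polynomials.

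By Riemann--Roch there is a nonzero holomorphic automorphic form $f$ of weight $k+2$. Put $\omega=\omega_f$ and
$$A=\Pi(\re\omega,\cdot),\qquad B=\im\omega.$$
Let $\nu=(v\bar v/y)^n$. This is a $G$-equivariant map from $\hyp$ to $V_m$, and $\Pi(v^k,\bar v^k)=y^k\nu$. By symmetry of $\Pi$,
$$A\wedge B=\tfrac i2\,\Pi(\omega\wedge\bar\omega)=\psi\,\nu\,\vol,\qquad\hbox{where }\psi=|f|^2y^{k+2}.$$
Let $\Delta=y^2(\partial_x^2+\partial_y^2)$. Then $\Delta\nu=n(n+1)\nu$. Indeed this holds for the coefficient $y^{-n}$ of $e_2^{2n}$, hence for all coordinates by equivariance and irreducibility.

The function $\psi$ descends to $S$. Let $u$ be the solution on $S$ of
$$n(n+1)u-\Delta u=\psi.$$
By the strong maximum principle, $u>0$ everywhere. With $*dx=dy$ and $*dy=-dx$, put
$$C=u*d\nu-\nu*du.$$
Then $dC=(u\Delta\nu-\nu\Delta u)\vol=A\wedge B$. So (\ref{flat}) holds, and we have an action of type $(m,r)$. The next proposition completes the proof of Theorem \ref{fuchs}.

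\begin{proposition}\label{positive}
This action has drift.
\end{proposition}

\preu Let $\eta$ be an invariant probability measure. By Proposition \ref{crit}, it is enough to show that $\hat C_0>0$ and $\int(\hat A\sigma)_0\,d\eta\geq0$. Both computations involve the polynomial
$$L(x)=\big((e_1^2+2xe_1e_2+e_2^2)^n\big)_0.$$
Since $n$ is odd, $L$ is odd. Its coefficients are nonnegative and $L'(0)>0$.

At the point $i$ we have $C(\partial_y)=u\,\partial_x\nu-\nu\,\partial_xu$, and $\nu_0(x+i)=L(x)+O(x^2)$. Thus $\hat C_0(1)=L'(0)u(i)$. By $G$-equivariance of $\nu$, the same computation gives
$$\hat C_0(g)=L'(0)\,u(g\cdot i)>0.$$

Now put $\xi=(ie_1+e_2)^k=\sum_j\xi_j$. We have $\hat\omega=F\xi$ for a smooth function $F:M\to\cc$. Hence $\sigma=\im\sum_j(R_jF)\xi_j$, and
\begin{equation}\label{quad}
(\hat A\sigma)_0=\frac12\im\sum_j\big(c_j\,\bar F\,R_jF+c'_j\,F\,R_jF\big),
\end{equation}
where $c_j=\Pi(\bar\xi_{-j},\xi_j)_0$ and $c'_j=\Pi(\xi_{-j},\xi_j)_0$. By symmetry of $\Pi$ we have $c'_{-j}=c'_j$. By invariance of $\eta$,
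$$\int F\,R_{-j}F\,d\eta=-\int F\,R_jF\,d\eta.$$
So the terms involving $c'_j$ cancel after integration.

To compute the $c_j$, observe that
$$(-ie_1+e_2)\cdot a_t(ie_1+e_2)=e^{t/2}e_1^2+2i\sinh(t/2)\,e_1e_2+e^{-t/2}e_2^2,$$
and that the determinant of the two factors is $-2i\cosh(t/2)$. Therefore
$$\sum_jc_je^{jt}=\Pi(\bar\xi,a_t\xi)_0=\cosh^{k-n}(t/2)\,L\big(i\sinh(t/2)\big).$$
Substituting $t=-i\theta$ gives
$$\sum_jc_je^{-ij\theta}=h(\theta),\qquad\hbox{where }h(\theta)=\cos^{k-n}(\theta/2)\,L\big(\sin(\theta/2)\big).$$
The function $h$ is real and odd. Hence $c_j=ib_j$ with $b_j$ real, and $h(\theta)=\sum_jb_j\sin(j\theta)$.

Let $\kappa$ be the spectral measure of $F$ in $L^2(\eta)$. This is the finite positive measure such that $\int\bar F\,(F\circ\varphi_t)\,d\eta=\int e^{itx}d\kappa(x)$. Then $\int\bar F\,R_jF\,d\eta=\int(j+ix)^{-1}d\kappa(x)$, and (\ref{quad}) yields
$$\int(\hat A\sigma)_0\,d\eta=\frac12\int Q(x)\,d\kappa(x),\qquad Q(x)=\sum_j\frac{j\,b_j}{j^2+x^2}.$$
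Finally, $h\geq0$ on $[0,2\pi]$ and $h(\theta+2\pi)=-h(\theta)$. So for $x>0$,
$$Q(x)=\int_0^\infty e^{-x\theta}h(\theta)\,d\theta=\frac1{1+e^{-2\pi x}}\int_0^{2\pi}e^{-x\theta}h(\theta)\,d\theta>0.$$
Since $Q$ is even and continuous, it is nonnegative on $\rr$.\bull

\section{Main theorem: dimension 4}

We now have a proper action on $\rr^5$. The product of a proper action with a trivial one is proper. So Theorem \ref{main} will follow once we exclude proper actions on $\rr^4$.

We use freely some standard facts about $\G$. The centralizer of a nontrivial element is cyclic. If $g$ and $h$ do not commute, they have no common nontrivial power, and $hgh^{-1}$ does not commute with $g$. A solvable normal subgroup is trivial.

\subsection{Margulis' argument}

Call an affine map $g$ {\it regular} if the underlying vector space is $E_g^+\oplus E^0_g\oplus E_g^-$, where $E^0_g$ is the space of fixed vectors of the linear part, and $E^+_g$, $E^-_g$ correspond to the eigenvalues of modulus greater and less than 1. Such a map preserves a unique affine subspace parallel to $E_g^0$, on which it is the translation by a vector $\tau_g$. Let $P_g$ be the sum of this affine subspace and $E^+_g$. The following is the argument behind the opposite sign lemma of \cite{Mar}.

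\begin{lemma}\label{marg}
Let $g,h\in\G$ be non commuting elements acting as regular affine maps. Suppose that $P_g$ meets $P_h$, and that $\tau_g+E_g^+$ meets $c\tau_h+E_h^+$ for some $c>0$. Then the group they generate does not act properly.
\end{lemma}

\preu Take $p$ in the first intersection and $z$ in the second. The sequences $g^{-n}(p+nz)$ and $h^{-\lfloor cn\rfloor}(p+nz)$ are bounded. The elements $h^{-\lfloor cn\rfloor}g^n$ are distinct and send the first sequence to the second.\bull

\begin{coro}\label{fixed}
Let a nonabelian subgroup of $\G$ act affinely, with linear part $V$. Suppose that it fixes every vector of a subspace $D$, that $V/D$ is irreducible of dimension 2 or 3, and that some element $g$ has no eigenvalue of modulus 1 on $V/D$. Then the action is not proper.
\end{coro}

\preu The map $g$ is regular, with $E_g^0=D$. Replacing $g$ by its inverse, we may assume that $P_g$ is a hyperplane or the whole space. By irreducibility, $g$ has a conjugate $h$ which does not commute with it and such that, in the first case, $P_h$ is not parallel to $P_g$. Then $P_g$ meets $P_h$. Moreover $\tau_h=\tau_g$, since $\tau_g\in D$.\bull

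\subsection{The linear part}

The reduction below follows the method used for the Auslander conjecture in \cite{FG} and \cite{AMS2}.

\begin{proposition}\label{reduce}
Suppose $\G$ acts properly on $\rr^4$, with linear part $V$. After passing to a subgroup of finite index, there are a discrete faithful representation $\iota$, characters $\chi,\chi':\G\to\rr_{>0}$, and a line $D\subset V$ on which $\G$ acts by $\chi$, such that $V/D\simeq V_3\otimes\chi'$.
\end{proposition}

\preu The action is free and faithful, with discrete image. We may assume that the Zariski closure of $\G$ is connected. Choose a term $\G'\subset[\G,\G]$ of the derived series whose Zariski closure $H$ is perfect. The group $\G'$ is normal and nonabelian, and $H$ is Zariski connected.

{\it Step 1: $H$ acts on some composition factor as $SO(q)$, for a nondegenerate quadratic form $q$ in three variables.} Let $V'\neq0$ be the direction of a minimal $H$-invariant affine subspace. Then $V'$ has no quotient of dimension 1, because a perfect group acts trivially on an affine line.

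By freeness, every element of $\G'$, hence of $H$, has the eigenvalue 1 on $V'$. Since $H$ is an irreducible variety, this already holds on one composition factor. The image of $H$ on each factor is semisimple. An irreducible real representation of a connected semisimple group, of dimension at most 4 and having the weight zero, is either trivial or the standard representation of such an $SO(q)$. Indeed the other nontrivial complex irreducible representations in these dimensions are the standard ones of $SL_2$, $SL_3$, $SL_4$, $Sp_4$, $SO_4$, and the symmetric cube for $SL_2$. None of them has the weight zero.

Suppose no factor $SO(q)$ occurs. Then $V'$ has a trivial factor. If $D$ is a maximal proper submodule, $V'/D$ has dimension 2 or 3, and all factors of $D$ have dimension 1. Being perfect, $H$ acts trivially on $D$. It acts on $V'/D$ as $SL_2$ or $SL_3$. In a Zariski dense subgroup of $SL(n,\rr)$, the elements with real eigenvalues of distinct moduli are Zariski dense \cite{BL}. So some element of $\G'$ has no eigenvalue of modulus 1 on $V'/D$. This contradicts Corollary \ref{fixed}.

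{\it Step 2: this factor is Fuchsian.} By Step 1, $V$ has an $H$-invariant line or hyperplane. Either is unique, hence $\G$-invariant. As $\G$ normalizes $H$, it acts on the factor of dimension 3 through $\rr^*\times SO(q)$. Pass to a subgroup of finite index containing $\G'$, so that $\G$ lies in a connected group of affine maps which is an extension of $SO_0(q)$ by a connected solvable group.

Auslander's theorem \cite[Theorem 8.24]{Rag} states that, in the quotient of a Lie group by a closed connected solvable normal subgroup, the closure of the image of a discrete subgroup has solvable identity component. Here that component is normalized by a Zariski dense subgroup of $SO(q)$, so it is trivial. The kernel of $\G\to SO_0(q)$ is solvable, so it is trivial too. Thus $\G$ embeds discretely in $SO_0(q)$, which must be $PSL(2,\rr)$. We lift this embedding to $\iota$. The factor is then $V_3\otimes\chi'$.

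{\it Step 3: there is an invariant line.} Suppose the invariant subspace found above is a hyperplane. Then $\G'$ acts on $V_3\times\rr$ by
$$\g(x,t)=(\g x+u_\g+t\,u'_\g,\ t).$$
For $\g\neq1$, the image of $\g-1$ in $V_3$ is a plane. It contains $u'_\g$, for otherwise $\g$ would fix a point. Hence, for every element of $H$, the linear part minus the identity has rank at most 2. So the linear part of $H$ is a proper subgroup of $SO(q)\ltimes V_3$, which projects onto $SO(q)$. It meets $V_3$ trivially, by irreducibility. Therefore it is semisimple, and the hyperplane has an invariant complement.\bull

\subsection{End of the proof}

We rule out the situation of Proposition \ref{reduce}, still assuming that the Zariski closure of $\G$ is connected. There are three cases.

\medskip\noindent{\it First case: $\chi'\neq1$.} Take $\g$ with $\chi'(\g)\neq1$. On the coset $\g[\G,\G]$, the character $\chi'$ is constant and the trace in $V_3$ is not. So some element of this coset has no eigenvalue 1 on $V/D$. Its eigenvalues are positive, so none has modulus 1. As in Step 1, all elements have the eigenvalue 1 on one fixed composition factor. Hence $\chi=1$, and Corollary \ref{fixed} gives a contradiction.

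\medskip\noindent{\it Second case: $\chi'=1$ and $\chi\neq1$.} For $g\neq1$, let $x_g,y_g\in\rr^2$ be attracting and repelling eigenvectors of $\iota(g)$ with $\det(x_g,y_g)=1$. In the quotient affine space $\rr^4/D$, the element $g$ translates along its invariant line by a vector $b(g)x_gy_g$. The number $b(g)$ is the classical Margulis invariant, and $b(g^n)=|n|b(g)$. If $\chi(g)\neq1$ then $b(g)\neq0$, since otherwise $g$ would fix a point of $\rr^4$.

Closed orbits in $M$ correspond to the nontrivial elements $g$ for which $\iota(g)$ has positive trace. For these, $b(g)$ is the period of $-\hat B_0$, where $B$ describes the quotient action. Likewise $\log\chi(g)$ is the period of a closed real 1-form. By Lemma \ref{mean}, we may apply Lemma \ref{periods} to the pairs $(b(g),\log\chi(g))$. The resulting subspace $\Lambda$ contains a vector with both coordinates nonzero. Taking inverses shows that it is stable under $(x,y)\mapsto(x,-y)$. Hence $\Lambda=\rr^2$, and there are $g,h$ with
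$$\chi(g)>1,\qquad\chi(h)>1,\qquad b(g)>0>b(h).$$
These elements do not commute. They are regular, and $D\subset E_g^+\cap E_h^+$. So we can check the hypotheses of Lemma \ref{marg} modulo $D$. There, $P_g$ and $P_h$ are planes with distinct directions $x_g\rr^2$ and $x_h\rr^2$, so they meet. The vector
$$b(g)\,x_gx_h/\det(x_g,x_h)$$
equals $b(g)x_gy_g$ modulo $x_g^2$, and $-b(g)x_hy_h$ modulo $x_h^2$. Lemma \ref{marg} applies with $c=-b(g)/b(h)$, a contradiction.

\medskip\noindent{\it Third case: $\chi=\chi'=1$.} Now $\G$ lies in the group $\mathcal G$ of the maps of $D\times V_3$ of the form
$$(t,x)\mapsto(t+\ell(x)+c,\ gx+u),$$
where $g\in PSL(2,\rr)$, $\ell\in V_3^*$, $u\in V_3$ and $c\in\rr$. The group $Z$ of translations along $D$ is central, and
$$\mathcal G/Z=PSL(2,\rr)\ltimes(V_3^*\oplus V_3).$$
By Theorem \ref{fuchs}(i), the resulting affine action of $\G$ on $V_3^*\oplus V_3$ is not proper. Using the Cartan decomposition, we get distinct elements of $\G$ of the form
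$$\g_n=z_nk_na_{t_n}l_n,$$
with $z_n\in Z$, $t_n\geq0$, and $k_n,l_n$ bounded in $\mathcal G$. We may assume that $k_n$ tends to some $k$.

Let $P$ be the hyperplane spanned by $D$, $e_1^2$ and $e_1e_2$. The maps $a_{-t_n}$ do not increase norms on $P$. Take $h\in\G$ such that $hkP$ is not parallel to $kP$. This only excludes the stabilizer of one point of $\partial\hyp$, which is cyclic. There is then a bounded sequence $p_n$ such that $p_n$ and $hp_n$ lie in $k_nP$ for large $n$. The points
$$q_n=\g_n^{-1}z_np_n=l_n^{-1}a_{-t_n}k_n^{-1}p_n,\qquad \g_n^{-1}h\g_n\,q_n=l_n^{-1}a_{-t_n}k_n^{-1}hp_n$$
remain bounded. By properness, $\g_n^{-1}h\g_n$ takes finitely many values.

Apply this to two such elements $h,h'$ which do not commute. For some $n\neq n'$, the element $\g_n\g_{n'}^{-1}$ commutes with both, so it is trivial. This contradiction proves Theorem \ref{main}.\bull

\section{Higher dimensions}

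\subsection{Two deformation lemmas}

Let $\alpha_1,\beta_1,\alpha_2,\beta_2,\ldots$ be standard generators of $\G$, and let $\G_i$ be the free subgroup generated by $\alpha_i,\beta_i$. It is Zariski dense in $G$. The first lemma is a classical computation, see \cite{Gol}.

\begin{lemma}\label{cocycle}
Let $Y$ be a $\G$-module on which $\G_i$ fixes no nonzero linear form. Then the map $u\mapsto u([\alpha_i,\beta_i])$, from cocycles of $\G_i$ to $Y$, is onto. Consequently a cocycle of $\G$ may be prescribed freely on the other generators, and every cocycle of $\G$ can be followed continuously under small deformations of the module.
\end{lemma}

\preu Dropping the index, we have
$$u([\alpha,\beta])=(1-\alpha\beta\alpha^{-1})u(\alpha)+(\alpha-[\alpha,\beta])u(\beta).$$
A linear form vanishing on all these vectors is fixed by $\alpha\beta\alpha^{-1}$ and by $\alpha\beta$, which generate $\G_i$. This proves surjectivity. The cocycles of $\G$ are thus the kernel of a surjective linear map which depends continuously on the module.\bull

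Call a positive character {\it small} if its logarithm is given by a closed 1-form of norm everywhere less than $1/2$. The second lemma is the usual stability argument, compare \cite{GT}.

\begin{lemma}\label{open}
Let $\rho_0$ be an action with drift, whose composition factors are one copy of $V_3$ and modules $V_2\otimes\chi$ with $\chi$ small. An action $\rho$ close enough to $\rho_0$ has drift, provided that the two linear parts either contain the same submodule $V_3$, or preserve the same nondegenerate quadratic form.
\end{lemma}

\preu The flat vector bundle of the direct sum of the composition factors has a dominated splitting into a uniformly contracted bundle, a neutral line and a uniformly expanded bundle. Such a splitting persists, and varies continuously, under perturbation of the representation. Every representation has conjugates arbitrarily close to the sum of its composition factors. So the splitting exists for $\rho_0$ and for $\rho$, and likewise on the dual bundles. We identify the bundles of $\rho$ and $\rho_0$ so that the time $T$ maps are close.

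Let $\Psi_0$ be the function giving the drift of $\rho_0$, and $\ell_0$ its linear part. If $\ell_0$ vanished along an orbit, $\Psi_0$ would be bounded above that orbit, which is impossible. Being invariant and bounded, $\ell_0$ therefore spans the dual neutral line. In the first case it takes a nonzero value on the invariant section $e_1e_2$. In the second case it has nonzero square norm. In both cases this quantity is continuous and flow invariant, hence constant.

The same normalization defines a section $\ell$ of the dual neutral line of $\rho$, which is flow invariant and close to $\ell_0$. Let $\Psi$ have linear part $\ell$ and agree with $\Psi_0$ on a fixed section of $\mathcal A$. Then $\Psi\circ\Phi_T-\Psi$ is constant on the fibres, and it is positive on that section.\bull

\subsection{Orthogonal groups}

We prove Theorem \ref{ortho}. The condition is necessary by \cite{AMS} for even $n$, and by Theorem \ref{main} for $n=1$. Let $n=2p+1$ with $p\geq1$. Notice that an action which maps equivariantly and affinely onto an action with drift also has drift.

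{\it Step 1: twisting.} Start from the product of our action of type $(3,2)$ with the linear action on $V_2^{p-1}$. Choose small characters $\chi_1,\ldots,\chi_p$, close to 1, such that the $2p$ restrictions of the $\chi_i^{\pm1}$ to $\G_2$ are distinct. By Lemma \ref{cocycle} for $\G_1$, we can perturb the linear part into an extension
$$0\to V_3\to U\to W\to0,\qquad W=\bigoplus_iV_2\otimes\chi_i.$$
By the same lemma, the cocycles of $\G$ in $\Hom(V_2\otimes\chi_i,V_3)$ restrict onto those of $\G_2$, among which the coboundaries form a proper subspace. So we can arrange that each extension $U_i\subset U$ of $V_2\otimes\chi_i$ by $V_3$ is non split over $\G_2$. The translation cocycle follows the perturbation, again by Lemma \ref{cocycle}. The new action has drift by Lemma \ref{open}.

{\it Step 2: lifting.} Give $V=W^*\oplus V_3\oplus W$ its natural form of signature $(2p+2,2p+1)$. The stabilizer of $W^*$ in $SO(V)$ acts on $V/W^*$ as the full group $(SO(V_3)\times GL(W))\ltimes\Hom(W,V_3)$, with kernel $\Lambda^2W^*$. The modules $\Lambda^2W^*$ and $W^*$ have no trivial composition factor, so their second cohomology groups vanish by Poincar\'e duality. Hence the representation on $U=V/W^*$ lifts to $SO(V)$, and then the translation cocycle lifts to $V$. We obtain an isometric action $\rho_0$ on $V$ with drift.

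{\it Step 3: the centralizer.} Let $Y\in\mathfrak{so}(V)$ commute with $\G_2$. The composition factors of $V$ under $\G_2$ are absolutely irreducible and pairwise non isomorphic. So $Y$ preserves every submodule. On the factor $V_3$ it is a skew scalar, hence zero. On $U_i$ it therefore factors through a map $V_2\otimes\chi_i\to U_i$, which is zero because $U_i$ is non split. Thus $YV\subset W^*$. Being skew, $Y$ vanishes on the orthogonal of $W^*$. It is then an equivariant map from $W$ to $W^*$, and so $Y=0$.

{\it Step 4: Zariski density.} The module $\mathfrak{so}(V)$ is self dual. By Step 3 and Lemma \ref{cocycle}, the commutator map of $SO(V)$ is a submersion at the images of $(\alpha_2,\beta_2)$. Any small change of the images of $(\alpha_1,\beta_1)$ can therefore be compensated by a small change of those of $(\alpha_2,\beta_2)$. A generic pair generates a Zariski dense subgroup of $SO(V)$. Hence the linear part of $\rho_0$ is a limit of Zariski dense representations. The translation cocycle follows by Lemma \ref{cocycle}, and the resulting actions have drift by Lemma \ref{open}.\bull

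\subsection{Connected components}

We finally prove Corollary \ref{comp}. Hitchin components contain no linear part of a proper action, by \cite{DZ}. By the work of Hitchin \cite{Hit}, for $N\geq3$ every other component contains a representation into $SO(N)$. There are two such components, distinguished by the second Stiefel--Whitney class $w_2$.

By Milnor \cite{Mil}, $\G$ has representations into $SL(2,\rr)$ whose plane bundles have Euler numbers 0 and 1. Take the product of either one with our action on $\rr^5$ and the trivial action on $\rr^{N-7}$. These two actions are proper and have different classes $w_2$.\bull

For our action on $\rr^5$, the class $w_2$ is the genus minus 1, modulo 2. For the actions on $\rr^6$ of \cite{DGK} it is zero. This leaves exactly the undecided components mentioned in the introduction.

\end{document}
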